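# Hermann's bound over the integers and the complexity of ideal membership in $\mathbb Z[x_1,\dots,x_n]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that ideal membership in $\mathbb Z[x_1,\dots,x_n]$, for polynomials of degree $d$ and height $h$, has certificates of degree at most $(2d)^{2^{n+1}}(h+1)$. This improves Aschenbrenner's bound $(2d)^{2^{O(n\log(n+1))}}(h+1)$, and we prove a lower bound of the same shape. We also extend Hermann's syzygy bound to all Prüfer domains and give a doubly exponential degree bound for strong Gröbner bases over $\mathbb Z$. Finally, we show that ideal membership over $\mathbb Z$ is complete for the class of problems that reduce in exponential space to ideal inclusion in $\mathbb Z$ itself.

## 1. Introduction

Let $n\ge1$ and $x=(x_1,\dots,x_n)$. A *certificate* for $f_0\in(f_1,\dots,f_s)$ is an identity $f_0=\sum g_if_i$, and its degree is $\max\deg g_i$. An integer polynomial has *height at most* $h\in\mathbb N$ if its coefficients have absolute value at most $2^h$.

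### Previous results

Let all $f_i$ have degree at most $d$. Over a field, Hermann's method [H] gives certificates, and generators of the syzygies, of degree at most $(2d)^{2^n}$. Growth of the form $d^{2^{\Omega(n)}}$ is unavoidable [MM, BS]. Ideal membership over $\mathbb Q$ is EXPSPACE-complete [MM, M].

Over $\mathbb Z$, the task of deciding membership with controlled complexity is known as Kronecker's problem. Gallo and Mishra [GM] analysed a Gröbner basis algorithm and obtained bounds that grow with $n$ like Ackermann's function. The best known bounds are due to Aschenbrenner [A1]:
$$(2d)^{2^{O(n\log(n+1))}}(h+1)\ \text{ for certificates},\qquad (2d)^{2^{O(n\log(n+1))}}\ \text{ for syzygies}.$$
He also showed that a uniform syzygy bound exists over Prüfer domains [A2]. His bounds are a basic tool for Diophantine equations over finitely generated domains [EG]. Noubissie's recent extension to $S$-integers [N] still has $(n+1)^n$ in the exponent.

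This leaves two questions. Is the true exponent over $\mathbb Z$ of size $2^{O(n)}$, as it is over fields? And what is the complexity of the decision problem, which these results place between EXPSPACE and doubly exponential time?

### New results

**Theorem A.** Let $R$ be a Prüfer domain and $A$ an $m\times s$ matrix over $R[x]$ with entries of degree at most $d$, where $d\ge1$. The solutions of $Ay=0$ are generated by finitely many solutions of degree at most
$$((m+1)d)^{2^{n-1}}-d.$$

**Theorem B.**

1. Let $Ay=b$ be a system of $m$ linear equations over $\mathbb Z[x]$ with entries of degree at most $d$ and height at most $h$, where $d\ge2$. If it is solvable over $\mathbb Z[x]$, it has a solution of degree at most
$$((m+1)d)^{2^{n+1}}(h+1).$$
In particular, ideal membership has certificates of degree at most $(2d)^{2^{n+1}}(h+1)$.
2. There is $c>0$ such that, for all large $n$ and all $h\ge1$, some true instance of ideal membership of degree at most $6$ and height at most $h$ has no certificate of degree below $2^{2^{cn}}h$.

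So for fixed $d\ge6$ the worst-case certificate degree is $2^{2^{\Theta(n)}}h$.

A *strong Gröbner basis* of $I\subseteq\mathbb Z[x]$ is a finite subset of $I$ such that the leading term of every nonzero $f\in I$, coefficient included, is divisible by the leading term of one of its members.

**Theorem C.** Let $I\subseteq\mathbb Z[x]$ be generated by polynomials of degree at most $d$ and height at most $h$, where $d\ge 2$. For every monomial order, $I$ has a strong Gröbner basis of degree at most
$$(2d)^{(n+6)4^{n-1}}(h+1)^{2^{n-1}}.$$

I know of no earlier doubly exponential bound for such bases. I do not claim that the power of $h+1$ is optimal.

Let DIV be the problem of ideal inclusion in $\mathbb Z$: given nonnegative integers $a_1,\dots,a_k$ and $b_1,\dots,b_l$ in binary, does $\gcd(a_1,\dots,a_k)$ divide every $b_j$? Let $\mathcal G$ be the class of languages that many-one reduce to DIV in work space $2^{N^{O(1)}}$. Here $N$ is the input length, and the write-only output tape is not counted.

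**Theorem D.** Ideal membership over $\mathbb Z$ is complete for $\mathcal G$ under polynomial-time many-one reductions. If the gcd of two integers can be computed in polylogarithmic space, then $\mathcal G=\mathrm{EXPSPACE}$.

The completeness statement is unconditional. I do not decide whether $\mathcal G=\mathrm{EXPSPACE}$. The theorem shows that membership in EXPSPACE is equivalent to this question about integer gcds.

### Method

Markwig and Ren [MR] compute $p$-adic Gröbner fans by treating $p$ as one more variable $t$, working modulo $p-t$, and requiring homogeneity only in the other variables. Initial ideals then live over $\mathbb F_p$. For example, if only $t$ has nonzero weight, the initial ideal of $J$ is $\bigoplus_i t^i\,\overline{(J:p^i)}$, where the bar denotes reduction modulo $p$.

We use this idea to obtain degree bounds, by slicing such initial ideals according to the power of $t$. We do not know presentations of the slices. We can, however, control their Hilbert functions, and §2 shows that this suffices. This replaces the Weierstrass division of [A1], whose nonlinear changes of variables cause the loss in the exponent.

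## 2. Regularity from the Hilbert function

Let $\Bbbk$ be a field and $P=\Bbbk[x_0,\dots,x_n]$. In this section all modules are finitely generated and graded. Put
$$\operatorname{reg}M=\max\{j-i:\operatorname{Tor}^P_i(M,\Bbbk)_j\neq0\},\qquad \beta(m,d)=((m+1)d)^{2^{n-1}}\quad(m,d\ge1).$$

**Definition.** A module $M$ is *$(m,d)$-complemented* if there is a module $M'$ such that $M\oplus M'$ is generated in degrees $0,\dots,d$ and has the Hilbert function of $P^m$.

We bound the regularity of such modules by a variant of Dubé's method [D]. See [L] for that method for modules, and [MSm] for the use of such filtrations to bound regularity.

For a subset $Y$ of the set $X$ of variables, regard $\Bbbk[Y]$ as a quotient of $\Bbbk[X]$. Call $\Bbbk[Y](-a)$ a *cone* of *shift* $a$ and dimension $|Y|$. Its regularity is $a$.

**Lemma 2.1 (Dubé).** For a monomial ideal $\mathfrak a$, the module $\Bbbk[X]/\mathfrak a$ has a finite filtration whose factors are cones, with the following property. For each factor of shift $a>0$ there is a factor of shift $a-1$ and at least the same dimension.

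*Proof.* Induct on the sum of the degrees of the minimal generators. The cases $\mathfrak a=0$ and $\mathfrak a=(1)$ are trivial. Otherwise choose $Y\subsetneq X$ of maximal size such that $\mathfrak a$ contains no monomial in the variables $Y$. Then $|Y|=\dim \Bbbk[X]/\mathfrak a$.

Pick $z\in X\setminus Y$ and put $X'=X\setminus\{z\}$. By maximality, $z$ divides a minimal generator. So the induction hypothesis applies to both ends of
$$0\to(\Bbbk[X]/(\mathfrak a:z))(-1)\to \Bbbk[X]/\mathfrak a\to \Bbbk[X']/(\mathfrak a\cap \Bbbk[X'])\to0.$$
Join the two filtrations. The property needs checking only for factors of shift $1$ coming from the left, and these have dimension at most $|Y|$. The right-hand module has dimension $|Y|$. It therefore has a factor of that dimension, and hence also one of that dimension and shift $0$. ∎

**Proposition 2.2.** If $M$ is $(m,d)$-complemented, then $\operatorname{reg}M\le\beta(m,d)-1$.

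*Proof.* Replace $M$ by $M\oplus M'$ and write it as a quotient of a free module generated in degrees $0,\dots,d$. Passing to an initial submodule preserves the Hilbert function and does not decrease graded Betti numbers. So we may assume
$$M=\bigoplus_i(P/\mathfrak a_i)(-d_i),\qquad 0\le d_i\le d,$$
with monomial ideals $\mathfrak a_i$. Filter each summand by Lemma 2.1. It suffices to show that every factor has shift less than $\beta=\beta(m,d)$.

Say that a factor has type $(a,c)$ if it has shift $a$ and dimension $n+1-c$. Let $N_c$ be the number of factors with second entry $c$, and put $U_c=d+N_1+\dots+N_c$.

Factors with $c=0$ occur only when $\mathfrak a_i=0$, and have $a\le d$. A factor of type $(a,c)$ with $c\ge1$ in the $i$-th summand comes with factors of all shifts $d_i,\dots,a$ whose second entries lie in $[1,c]$. Hence
$$a\le U_c-1.\tag{1}$$

Comparing Hilbert series in the variable $1-u$ gives $\sum(1-u)^au^c=m$, where the sum is over all factors. Therefore $N_0=m$, and the coefficient of $u^j$ gives
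$$N_j\le\sum_{\text{factors with }c<j}\binom a{j-c}\qquad(j\ge1).\tag{2}$$

Put $B_j=((m+1)d)^{2^{j-1}}$. We claim that $U_j\le B_j$ for $1\le j\le n$. For $j=1$, (2) gives $N_1\le md$, as required.

Let $j\ge2$. For $1\le c<j$, induction, (1) and the inequality $j-c\le2^{j-c-1}$ give
$$\binom a{j-c}\le(B_c-1)^{j-c}\le B_{j-1}-1.$$
So $N_j\le md^j+(U_{j-1}-d)(B_{j-1}-1)$, and
$$U_j\le d+md^j+(U_{j-1}-d)B_{j-1}\le B_{j-1}^2+d+md^j-dB_{j-1}\le B_j.$$
The last step uses $d+md^j\le dB_1^{j-1}\le dB_{j-1}$. This proves the claim.

Thus all factors of positive dimension have shift less than $\beta$. The sum of their Hilbert functions is therefore a polynomial in degrees $j\ge\beta$. It equals $m\binom{j+n}n$ for large $j$, hence for all $j\ge\beta$. So there is no zero-dimensional factor of shift at least $\beta$. ∎

**Corollary 2.3.** Let $\beta=\beta(m,d)$.

(a) The quotient of an $(m,d)$-complemented module by a submodule generated in degrees at most $d$ is $(m,d)$-complemented.

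(b) Suppose $(P/\mathfrak b)(-a)$ is $(m,d)$-complemented, where $0\le a\le d$. Then every monomial initial ideal of $\mathfrak b$ is generated in degrees at most $\beta$. If $\mathfrak b$ contains a power of $x_0$, then $x_0^\beta\in\mathfrak b$.

*Proof.* For (a), add the submodule to the complement.

For (b), apply Proposition 2.2 to $(P/\operatorname{in}\mathfrak b)(-a)$, which has the same Hilbert function. For the last assertion, take an order in which $x_0$ is the smallest variable. Then $x_0^\beta\in\operatorname{in}\mathfrak b$. Since $x_0^\beta$ is the smallest monomial of its degree, it lies in $\mathfrak b$. ∎

## 3. Syzygies

**Lemma 3.1.** Let $V$ be a valuation domain with residue field $\Bbbk$, and let $S=V[x_0,\dots,x_n]$. Let $J\subseteq S^m$ be generated by finitely many homogeneous elements of degree at most $d$. Then $J\otimes_V\Bbbk$ is $(m,d)$-complemented.

Note that $J\otimes_V\Bbbk$ is the abstract tensor product, not the image of $J$ in $P^m$.

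*Proof.* Let $Q$ be $S^m/J$ modulo its $V$-torsion. The $V$-modules $J_j$ and $Q_j$ are finitely generated and torsion-free, hence free. Their ranks add up to $m\binom{j+n}n$. So $Q\otimes_V\Bbbk$, which is generated in degree $0$, is a complement. ∎

For $V=\mathbb Z_{(p)}$, the complement is the quotient by the stable slice $\overline{(J:p^\infty)}$ of the initial module. Equalities of Hilbert functions of this kind are familiar in tropical geometry [MSt, §2.4]. Hilbert series were also used in [DVY] to compute syzygies over valuation domains.

*Proof of Theorem A.* Let $S=R[x_0,\dots,x_n]$ and $\beta=\beta(m,d)$. Homogenize the columns of $A$ to degree exactly $d$. They generate a module $J\subseteq S^m$, and we have an exact sequence
$$0\to Z\to S(-d)^s\to J\to0.$$
The solutions of $Ay=0$ are the dehomogenizations of the homogeneous elements of $Z$. Elements of $Z_j$ have entries of degree $j-d$.

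Each $J_j$ is finitely generated and torsion-free over $R$, hence projective. So the sequence splits over $R$ in each degree, and $Z_j$ is finitely generated. It suffices to prove that $Z_j=S_1Z_{j-1}$ for $j>\beta$.

This can be checked locally, so let $R$ be a valuation domain with residue field $\Bbbk$. The sequence stays exact after tensoring with $\Bbbk$. By Lemma 3.1 and Proposition 2.2, $\operatorname{reg}(J\otimes\Bbbk)<\beta$. Hence $Z\otimes\Bbbk$ is generated in degrees at most $\beta$. Nakayama's lemma, applied to $Z_j/S_1Z_{j-1}$, finishes the proof. ∎

## 4. Certificates

Assume the hypotheses of Theorem B(1) and put $\beta=\beta(m,d)$. We first run Hermann's elimination over $\mathbb Q$ and keep track of the denominator.

**Lemma 4.1.** If $Ay=b$ is solvable over $\mathbb Q[x]$, there is an integer $\delta\ge1$ with
$$2+\log_2\delta\le\beta^2(h+\beta)$$
such that $Ay=\delta b$ has a solution over $\mathbb Z[x]$ of degree at most $2\beta$.

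*Proof.* Define the norm of a column as the sum of the absolute values of all its coefficients. Define the norm of a system as the largest norm of a column of $(A\mid b)$. Initially it is at most $m2^h(n+1)^d$.

*One elimination step.* Consider an integer system with $\mu$ equations and entries of degree at most $d$ in $x_1,\dots,x_\ell$, solvable over $\mathbb Q[x_1,\dots,x_\ell]$. Let $\Delta$ be a nonzero minor of $A$ of maximal size, with $\Delta=1$ if $A=0$. Put $\nu=\deg\Delta\le\mu d$.

A substitution $x_i\mapsto x_i+c_ix_\ell$ for $i<\ell$, with suitable integers $0\le c_i\le\mu d$, makes the coefficient of $x_\ell^\nu$ in $\Delta$ a nonzero constant. This substitution is invertible over $\mathbb Z$, preserves degrees, and multiplies the norm by at most $(1+\mu d)^d$.

Call the columns of $\Delta$ pivots. For each other column $j$, Cramer's rule gives a kernel vector with entry $\Delta$ at $j$ and all other nonzero entries at pivots. Subtracting multiples of these vectors, we obtain a rational solution with $\deg_{x_\ell}y_j<\nu$ at all non-pivots.

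For a pivot $i$, Cramer's rule writes $\Delta y_i$ as a combination of $1$ and these $y_j$, whose coefficients are minors of $(A\mid b)$ up to sign. Hence all entries of $y$ have degree at most $\mu d$ in $x_\ell$.

Expand $y$ in the powers $1,x_\ell,\dots,x_\ell^{\mu d}$ and compare coefficients. This gives a rationally solvable integer system in $x_1,\dots,x_{\ell-1}$ with $\mu'=\mu(\mu d+d+1)$ equations. The expansion increases neither the degree nor the norm. Also
$$(\mu'+1)d\le((\mu+1)d)^2.$$

*Iteration.* After $i$ steps, the number $m_i$ of equations satisfies $(m_i+1)d\le((m+1)d)^{2^i}$. After $n$ steps we have a system over $\mathbb Z$ with $m_n+1\le\beta^2/d$. Its norm is at most
$$m2^h(n+1)^d((m+1)d)^{d(2^n-1)}\le2^h\Big(\tfrac{n+1}2\beta^2\Big)^d\le2^{h+d\beta}.$$
The last inequality holds because $\beta\ge4$ if $n=1$, and $\beta\ge\max(16,n+1)$ if $n\ge2$.

Let $\delta$ be the absolute value of a nonzero minor of maximal size of the final matrix. By Cramer's rule, the final system has an integer solution once its right side is multiplied by $\delta$. A determinant is at most the product of the norms of its columns, so
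$$2+\log_2\delta\le(m_n+1)(h+d\beta)\le\beta^2(h+\beta).$$
Undoing the steps gives an integer solution of $Ay=\delta b$ of degree at most $\sum_{i<n}m_id\le2\beta$. ∎

The next argument combines a colon ideal with a rational denominator, as in [A1].

*Proof of Theorem B(1).* Let $S=\mathbb Z[x_0,\dots,x_n]$. Homogenize the columns of $A$, and $b$, to degree exactly $d$. Let $J\subseteq S^m$ be generated by the former and let $\tilde b$ be the latter. Put
$$J'=J+S\tilde b,\qquad\mathfrak c=\{g\in S:g\tilde b\in J\}.$$
For $a\in\mathbb Z$, we have $ax_0^k\in\mathfrak c$ exactly when $Ay=ab$ has an integer solution of degree at most $k$. So $\mathfrak c$ contains a power of $x_0$ by hypothesis, and it contains $\delta x_0^{2\beta}$ by Lemma 4.1.

Fix a prime $p$ and let $\bar{\mathfrak c}$ be the image of $\mathfrak c$ in $P=S/pS$. Since $J'/J\cong(S/\mathfrak c)(-d)$, the module $(P/\bar{\mathfrak c})(-d)$ is the quotient of $J'\otimes\mathbb F_p$ by a submodule generated in degree $d$. Lemma 3.1 for $\mathbb Z_{(p)}$ and Corollary 2.3 give
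$$x_0^\beta\in\mathfrak c+pS.$$

Let $e=\lfloor\log_2\delta\rfloor$. Taking $e$-th powers gives $x_0^{e\beta}\in\mathfrak c+p^{v_p(\delta)}S$ for every $p$. By the Chinese remainder theorem, $x_0^{e\beta}\in\mathfrak c+\delta S$. Multiplying by $x_0^{2\beta}$ gives $x_0^{(e+2)\beta}\in\mathfrak c$. Finally,
$$(e+2)\beta\le\beta^3(h+\beta)\le\beta^4(h+1)=((m+1)d)^{2^{n+1}}(h+1).\qquad∎$$

## 5. Strong Gröbner bases

Assume the hypotheses of Theorem C. Put $\beta=\beta(1,d)$ and $D=\beta+n$. Note that $\beta\ge(2d)^n\ge4^n$.

Let $J\subseteq S=\mathbb Z[x_0,\dots,x_n]$ be generated by the degree-$d$ homogenizations of the generators of $I$. Order the monomials of $S$ first by degree and then by their dehomogenizations.

For a monomial $u$, the leading coefficients of the elements of $J$ with leading monomial $u$ form, together with $0$, an ideal $c(u)\mathbb Z$, where $c(u)\ge0$. If $v\mid u$, then $c(u)\mid c(v)$.

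Let $L$ be the set of monomials with $c(u)\ne0$. We use the same letter for the ideal that it generates over any coefficient ring. For $u\in L$, choose a homogeneous $g_u\in J$ with leading term $c(u)u$. The $g_u$ of degree $j$ form a $\mathbb Z$-basis of $J_j$. Put
$$\Pi_j=\prod_{u\in L,\ \deg u=j}c(u).$$

For every prime $p$, with $P=S/pS$, the modules $P/L$ and $J\otimes\mathbb F_p$ complement each other. Hence both have regularity less than $\beta$, and $L$ is generated in degrees at most $\beta$.

**Lemma 5.1.**

(a) $\log_2\Pi_j\le\binom{j+n}n(h+dn)$.

(b) For $j>D$, we have $\prod_{i=0}^{n+1}\Pi_{j-i}^{(-1)^i\binom{n+1}i}=1$.

*Proof.* (a) Project $J_j$ to the coordinates indexed by $L$. By triangularity, the image is a lattice of index $\Pi_j$. It is spanned by projections of monomial multiples of the generators, and these have $\ell^1$-norm at most $2^h(n+1)^d\le2^{h+dn}$. The index divides the determinant of any maximal independent set of these vectors, which gives (a).

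(b) A bounded exact complex $C$ of finite-dimensional $\mathbb Q$-vector spaces with chosen bases has a determinant [GKZ, Appendix A]. With a suitable sign convention, its absolute value $\tau$ has the following standard properties.

- Changing the basis of each $C_i$ by a matrix $T_i$ multiplies $\tau$ by $\prod|\det T_i|^{(-1)^i}$.
- If the bases span an exact complex of $\mathbb Z$-modules, then $\tau=1$.
- If $C$ is filtered by subcomplexes spanned by basis vectors, with exact successive quotients, then $\tau$ is the product of its values on the quotients.

Let $C$ be the degree-$j$ part of the Koszul complex of $J$, so $C_i=\bigwedge^i\mathbb Z^{n+1}\otimes J_{j-i}$. Since $j>\beta+n$ and $\operatorname{reg}(J\otimes\mathbb F_p)<\beta$, the complex $C\otimes\mathbb F_p$ is exact for all $p$. So $C$ is exact. Likewise, the degree-$j$ part $C'$ of the Koszul complex of $L\subseteq S$ is exact, because $\operatorname{reg}(P/L)<\beta$ for all $p$.

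Let $e_T$, for $T\subseteq\{0,\dots,n\}$, be the standard basis of the exterior algebra. In the bases $e_T\otimes g_u$, the complex $C\otimes\mathbb Q$ has $\tau=1$.

Now use the bases $e_T\otimes g_u/c(u)$, and label each such vector with the monomial $u\prod_{i\in T}x_i$. The differential does not increase labels. The associated graded complex is $C'\otimes\mathbb Q$ with its monomial basis, so again $\tau=1$.

The change of basis in $C_i$ has determinant $\Pi_{j-i}^{\binom{n+1}i}$. This proves (b). ∎

*Proof of Theorem C.* Fix $p$. Put $\lambda(u)=v_p(c(u))$ for $u\in L$, and $\ell(j)=v_p(\Pi_j)$. Replacing $p$ by a variable $t$ turns the leading terms into the monomials $t^{\lambda(u)}u$. The slices of the resulting ideal are the monomial ideals
$$L^{(i)}=(u\in L:\lambda(u)\le i)\subseteq P=S/pS.$$
We bound the degrees of their generators.

By Lemma 5.1(a), and since $D+1\le2\beta$ and $dn\le\beta$,
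$$\sum_{j\le D}\ell(j)\le\binom{D+n+1}{n+1}(h+dn)\le\Theta:=2^{n+1}\beta^{n+2}(h+1).$$
By Lemma 5.1(b),
$$\sum_j\ell(j)z^j=\frac{\sum_{a=0}^D\kappa_az^a}{(1-z)^{n+1}}$$
for certain integers $\kappa_a$. The positive $\kappa_a$ add up to at most $2^n\Theta$.

We may assume $J\ne0$. The maximum $e$ of $\lambda$ is attained at a minimal generator of $L$, so $e\le\Theta$. For $i\ge e$ we have $L^{(i)}=L$.

Suppose $e\ge1$. The module $M=\bigoplus_{i=0}^{e-1}P/L^{(i)}$ has Hilbert function $e\dim(P/L)_j+\ell(j)$. Let $M'$ be the direct sum of

- $e$ copies of $J\otimes\mathbb F_p$;
- $|\kappa_a|$ copies of $P(-a)$, for each $a$ with $\kappa_a<0$;
- $\kappa_a$ copies of $P/(x_0^a)$, for each $a$ with $\kappa_a>0$.

Then $M\oplus M'$ is generated in degrees $0,\dots,D$ and has Hilbert series $\mu/(1-z)^{n+1}$, where $\mu=e+\sum_{\kappa_a>0}\kappa_a$. We have $\mu+1\le2^{n+1}\Theta$. By Corollary 2.3(b), every $L^{(i)}$ is generated in degrees at most
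$$G=\big(2^{2n+3}\beta^{n+3}(h+1)\big)^{2^{n-1}}.$$
This also holds if $e=0$, and $G$ does not depend on $p$.

Given $u\in L$, let $u'$ be obtained by lowering every exponent larger than $G$ to $G$. Every monomial of degree at most $G$ that divides $u$ also divides $u'$. Hence $u'\in L^{(\lambda(u))}$ for every $p$, and so $c(u')=c(u)$. The $g_u$ with $\deg u\le(n+1)G$ therefore form a strong Gröbner basis of $J$.

Every element of $I$ is the dehomogenization of a homogeneous element of $J$, and dehomogenization respects leading terms. So this basis dehomogenizes to a strong Gröbner basis of $I$. Finally, $n+1\le2^{2^{n-1}}$ and $2^{2n+4}\le\beta^3$ give
$$(n+1)G\le\big(\beta^{n+6}(h+1)\big)^{2^{n-1}}=(2d)^{(n+6)4^{n-1}}(h+1)^{2^{n-1}}.\qquad∎$$

## 6. The lower bound

We use the following consequence of [MM, Lemmas 6 and 8]. In the notation of that paper, $\sigma=SC_1$, $\varphi=FC_1$ and $B=B_1$.

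**Mayr–Meyer lemma.** Let $E=2^{2^k}$. In time polynomial in $k$ one can construct a set $\mathcal P$ of $O(k)$ differences of monomials of degree at most $5$ in $O(k)$ variables, a variable $B$, and quadratic monomials $\sigma,\varphi$, with the following property. For the congruence $\equiv$ on monomials generated by $\mathcal P$, we have $\sigma\equiv\varphi B^E$. In this congruence class, $\sigma$ is the only multiple of $\sigma$, and $\varphi B^E$ is the only multiple of $\varphi$.

A *system* has two kinds of variables, *states* and *ordinary variables*, all with weights in $\mathbb N^r$. Its *relations* are weight-homogeneous integer polynomials that are linear forms in the states. Some relations are designated *long*. These have the form $qy^E-q'$, where $q,q'$ are states and $y$ is an ordinary variable of nonzero weight.

A monomial, or a monomial multiple of a relation, is *legal* if it involves only variables of the system, is linear in the states, and has weight $(E,\dots,E)$.

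To *compress* the system, treat each long relation $qy^E-q'$ as follows. Introduce a new state $u$ and a copy of $\mathcal P$ in new variables, except that $B$ is identified with $y$. Replace the relation by
$$q-u\varphi,\qquad q'-u\sigma,\qquad u\mathcal P.$$

**Lemma 6.1.** Let $f$ be a legal state. If $f$ lies in the ideal of the system, then it lies in the ideal of the compressed system. Conversely, suppose $f$ has a certificate of degree at most $\Gamma$ in the compressed system. Then $f$ is an integer combination of legal multiples $\nu R$ of original relations $R$, with $\deg\nu\le\Gamma$.

*Proof.* Modulo the new relations, $qy^E=u\varphi y^E=u\sigma=q'$. This proves the first assertion.

For the converse, fix a long relation and a legal monomial $q\nu$. For every monomial $\nu'$ we claim that
$$\varphi\nu\equiv\varphi\nu'\ \Rightarrow\ \nu'=\nu,\qquad\quad\varphi\nu\equiv\sigma\nu'\ \Rightarrow\ \nu=\nu'y^E.\tag{3}$$
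Variables outside this copy of $\mathcal P$ can be cancelled. So we may assume $\nu=y^a$, where $a\le E$ by legality. Multiplying by $y^{E-a}$ and applying the Mayr–Meyer lemma gives (3).

Define a $\mathbb Z$-linear map $\psi$ on the monomials of the compressed system that are linear in the states. It fixes legal monomials. For the new state $u$ of a long relation $qy^E-q'$, it sends $u\mu$ to $q\nu$ if $\mu\equiv\varphi\nu$ with $q\nu$ legal. It sends all other monomials to $0$. By (3), it is well defined.

Let $\nu$ be a monomial without states. By the definition and (3):

- $\psi$ kills $\nu u\mathcal P$ and $\nu(q-u\varphi)$;
- $\psi$ sends $\nu(q'-u\sigma)$ to $\nu(q'-qy^E)$ if $q'\nu$ is legal, and to $0$ otherwise;
- for an unchanged relation $R$, $\psi$ fixes $\nu R$ if it is legal, and kills it otherwise.

Now apply $\psi$ to the part of the certificate that is linear in the states. ∎

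*Proof of Theorem B(2).* Take ordinary variables $c,\bar c,X$ of weights $1,1,0$, and states $q,z,z'$ of weights $0,E,E$. Take the relations
$$q\bar c-qcX,\qquad q\bar c^E-z,\qquad qc^E-z',\qquad z'-2z,\qquad2^hz,$$
of which the second and third are long. They imply $z=2X^Ez$, hence $z=2^hX^{Eh}z=0$. So $z$ lies in the ideal of the compressed system, which has $O(k)$ variables, degree at most $6$ and height at most $h$.

Suppose $z$ has a certificate of degree $\Gamma$ there, and apply Lemma 6.1. The legal multiples of $2^hz$ are the $2^hzX^i$. So $z-2^hz\,g(X)$ lies in the ideal of the first four relations, for some $g\in\mathbb Z[X]$ of degree at most $\Gamma$.

Choose $\xi\in\overline{\mathbb Q}_2$ with $\xi^E=1/2$. The first four relations vanish at
$$q=c=z'=1,\qquad\bar c=X=\xi,\qquad z=1/2.$$
Hence $g(\xi)=2^{-h}$. But $v_2(g(\xi))\ge-\Gamma/E$, so $\Gamma\ge Eh=2^{2^k}h$. ∎

## 7. Complexity: proof of Theorem D

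We use standard facts about small-space computation. Iterated sums, iterated products and quotients of integers can be computed in polylogarithmic space. So can ranks over $\mathbb Q$, and determinants of matrices of densely written bivariate integer polynomials [BCP, Be, Mu]. Space-bounded computations can be composed by recomputing intermediate bits.

### The upper bound

**Lemma 7.1.** Solvability of an integer linear system $My=v$ reduces to DIV in polylogarithmic space.

*Proof.* Let $\rho=\operatorname{rank}M$. We may assume $\operatorname{rank}(M\mid v)=\rho\ge1$, since the other cases are decided at once.

For a matrix of rank $\rho$, let $\Delta$ denote the gcd of its $\rho\times\rho$ minors. It is the index of the column lattice in its saturation. So the system is solvable exactly when $\Delta(M)$ divides $\Delta(M\mid v)$. It suffices to compute, for any $M$ of rank $\rho$, a list of integers with gcd $\Delta(M)$.

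Giesbrecht [Gi] treats integer systems by random preconditioning. We use instead the matrices $W(u)=(u^{ij})$ of Gabizon and Raz [GR], with rows $1\le i\le\rho$ and as many columns $j=1,2,\dots$ as needed. We claim that the coefficients of
$$\det\big(W(u)\,M\,W(u')^{\mathsf T}\big)\in\mathbb Z[u,u']$$
have gcd $\Delta(M)$.

The Smith form gives $M=B\Sigma C^{\mathsf T}$, where $\Sigma$ is $\rho\times\rho$ with determinant $\Delta(M)$, and $B,C$ have rank $\rho$ modulo every prime. By Gauss's lemma, it suffices to show that $\det(W(u)B)$ is nonzero modulo every prime $p$. The same argument then applies to $C$.

After column operations over $\mathbb F_p$, the polynomials $B_l(z)=\sum_jB_{jl}z^j$ have distinct degrees $e_l$. The $(i,l)$ entry of $W(u)B$ is $B_l(u^i)$, which has degree $ie_l$. By the rearrangement inequality, exactly one permutation contributes a term of highest degree to the determinant. So the determinant is nonzero. ∎

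Now take an instance of ideal membership of length $N$, written as sums of monomials with binary coefficients and exponents. By Theorem B it is equivalent to an integer linear system of size $2^{2^{O(N)}}$. Each entry of this system is zero or an input coefficient, and can be found from its indices in space $2^{O(N)}$. Lemma 7.1 now gives a reduction to DIV in space $2^{O(N)}$. So ideal membership lies in $\mathcal G$. (Aschenbrenner's bound would also suffice for this, with space $2^{O(N\log N)}$.)

### Hardness

Consider a language in $\mathcal G$ and an input $w$ of length $N$. Let $(a_i),(b_j)$ be the resulting instance of DIV and let $g=\gcd(a_i)$.

We may assume that $g$ is odd. Indeed, the reduction can itself decide the case $g=0$ and compare $2$-adic valuations. It then outputs either a fixed instance or the same lists with each nonzero $a_i$ replaced by its odd part. We may also assume that numbers are printed with the least significant bit first.

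A Turing machine using space $s$ can be simulated by a counter program with a fixed number of counters, each bounded by $2^{O(s)}$ [FMR, MM]. So from $w$ we can construct in polynomial time a deterministic counter program with printing instructions and $r=O(1)$ counters. It has two entry states:

- From $q_b$ with all counters zero, it prints $b_1\#b_2\#\cdots\#b_l$ and halts.
- From $q_a$ with first counter $i$, it clears the other counters, prints $a_i$ and halts. It prints nothing if there is no $a_i$.

Choose $k=N^{O(1)}$ so large that $E=2^{2^k}$ exceeds the number of the $a_i$, and that these runs keep all counters in $[0,E]$ if they start there. Any other run that tries to exceed $E$ is regarded as stopping.

We turn the program into a system. The ordinary variables are $X$, of weight $0$, and $c_j,\bar c_j$, of weight the $j$-th unit vector, for $1\le j\le r$. The program states and an extra state $z$ have weight $0$. The configuration with state $q$ and counter values $n_j$ is the legal monomial $q\prod_jc_j^{n_j}\bar c_j^{E-n_j}$. Each instruction gives relations as follows.

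| Instruction at $q$ | Relations |
|---|---|
| increment counter $j$, go to $q'$ | $q\bar c_j-q'c_j$ |
| if counter $j$ is $0$ go to $q'$, else decrement it and go to $q''$ | $q\bar c_j^E-\hat q,\quad q'\bar c_j^E-\hat q,\quad qc_j-q''\bar c_j$ |
| print the bit $\varepsilon$, go to $q'$ | $q-2q'-\varepsilon z$ |
| print $\#$, go to $q'$ | $q-Xq'$ |
| halt | $q$ |

We add the relation $q_a$, the relations $z(c_j-\bar c_j)$, and the relations $s_{j-1}\bar c_j^E-s_j$ for $1\le j\le r$, where $s_0=q_b$. The new states $\hat q$ and $s_1,\dots,s_r$ get the weights that make the relations homogeneous. The relations containing an exponent $E$ are long.

The state $f=s_r$ is legal, and the compressed system can be built in polynomial time. We claim that $f$ lies in its ideal exactly when $g$ divides all $b_j$.

Give each configuration a *value* in $\mathbb Z_2[[X]]$, where $\mathbb Z_2$ is the ring of $2$-adic integers. Run the program from that configuration. Each printed bit $1$ contributes $2^\alpha X^\gamma$, where $\alpha$ bits and $\gamma$ symbols $\#$ were printed before it. The sum converges even if the run is infinite.

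A configuration in state $q_a$ has value $a_i$ or $0$, and every $a_i$ occurs. The configuration in state $q_b$ with zero counters has value
$$\omega=\sum_j2^{\alpha_j}b_jX^{j-1}$$
for some integers $\alpha_j\ge0$. Since $g$ is odd, $g$ divides all $b_j$ exactly when $\omega\in g\mathbb Z[X]$.

Suppose $\omega\in g\mathbb Z[X]$. Modulo the relations, all monomials $z\prod_jc_j^{n_j}\bar c_j^{E-n_j}$ equal one element $\zeta$. By induction on the length of the run, every configuration that reaches a halt instruction equals its value times $\zeta$. The relation $q_a$ then gives $a_i\zeta=0$ for all $i$, so $g\zeta=0$. Thus $f=\omega\zeta=0$. By Lemma 6.1, $f$ lies in the compressed ideal.

For the converse, extend the value $\mathbb Z[X]$-linearly to all legal monomials. Those in state $z$ without $X$ get value $1$. Those in a state $\hat q$ or $s_j$ get the value dictated by the long relations. The two relations for $\hat q$ dictate the same value, because they describe a step that prints nothing.

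Then $f$ has value $\omega$. The legal multiples of the relation $q_a$ have values in $g\mathbb Z[X]$, and the legal multiples of all other relations have value $0$. So if $f$ lies in the compressed ideal, Lemma 6.1 gives $\omega\in g\mathbb Z[X]$. This proves the claim, and hence completeness.

### Reduction to gcds of two integers

Consider an instance of DIV of length $N$. We may assume $a_1\ne0$. Put $g=\gcd(a_i)$, $T=N^2+1$, and
$$g_t=\gcd\Big(a_1,\sum_ia_it^i\Big)\qquad(1\le t\le T).$$
Each $g_t$ is a multiple of $g$. At most $N$ primes $p>T$ divide $a_1$. Modulo each of them, the polynomial $\sum_i(a_i/g)t^i$ is nonzero and has at most $N$ roots. So some $t\le T$ satisfies $v_p(g_t)=v_p(g)$ for all $p>T$.

Therefore $g\mid b$ holds exactly when both of the following hold:

- $v_p(b)\ge\min_iv_p(a_i)$ for all primes $p\le T$;
- $g_t$ divides $(T!)^Nb$ for some $t\le T$.

If gcds of two integers can be computed in polylogarithmic space, this decides DIV in polylogarithmic space. Composing with the reductions gives $\mathcal G\subseteq\mathrm{EXPSPACE}$. The reverse inclusion is trivial. ∎
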